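# The exact boundary of testability in high-dimensional linear models

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a dense high-dimensional linear model, one coefficient can be tested at the rate $n^{-1/2}+sn^{-1}\log p$, where $s$ is the sparsity of the corresponding row of the precision matrix. We ask which alternatives are testable, and with what power. The answer is governed by Wyner's common information between the feature and the response given the controls. We derive the asymptotic power envelope, in which the number of nats that the null model can conceal is subtracted from this information. The resulting boundary extends to multivariate and non-convex hypotheses. Using optimal transport, we construct one test that has finite-sample level $\alpha$ for every design and every response model. In ultra-high dimensions it attains the exact minimax power. Finally, for a discrete feature and response, we show that the same quantity determines how large a model must be before conditional independence becomes untestable.

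## 1. Introduction

Genetic association studies and policy evaluations often ask whether one feature affects a response after adjusting for far more controls than there are observations. Little is usually known about how the response depends on these controls. Bradic, Fan and Zhu (2022), henceforth BFZ, showed that such knowledge is unnecessary. Consider

$$
\mathbf y=\mathbf Z\beta+\mathbf W\gamma+\boldsymbol\varepsilon,\qquad \mathbf Z=\mathbf W\pi+\mathbf V, \tag{1}
$$

with $n$ observations and $p$ Gaussian controls. If $\pi$ has at most $s$ nonzero entries, then $\beta$ can be tested at the rate $n^{-1/2}+sn^{-1}\log p$, even for dense $\gamma$. At a small multiple of $sn^{-1}\log p$, a whole class of alternatives is *uniformly non-testable*: no valid test beats a coin toss against any of them.

These results locate the boundary of testability up to large constants, in bounded Gaussian models. They do not say what power is attainable, or what property of an alternative makes it testable. BFZ close by asking for the set of points at which optimal tests exist, and for a theory of multivariate and non-convex hypotheses. They also leave open the dependence on the $\ell_2$-norm of the coefficients.

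Our main result is a formula for the best attainable power. Let $\rho$ be the partial correlation of the feature and the response, and let $s=p^{c+o(1)}$ with $c<1/2$. Under the conditions of Corollary 1, the largest power of a level-$\alpha$ test of $\beta=0$ is

$$
\Phi\left(\sqrt n\left\{\operatorname{artanh}|\rho|-(\kappa(c)+o(1))\frac{s\log p}{n}\right\}_+-z_\alpha\right)+o(1), \tag{2}
$$

where $\kappa$ is explicit and $\kappa(0)=1$. For $c=0$ the formula runs from the classical regime $s\log p\ll\sqrt n$, through the critical regime $s\log p\asymp\sqrt n$, to $s\log p\gg n$.

The quantity $\operatorname{artanh}|\rho|$ is Wyner's common information: the least information that a hidden variable must carry about two variables in order to explain their dependence. Choosing $s$ controls out of $p$ can conceal about $s\log p$ nats. A dependence is testable when explaining it away would cost more than that. Common information is linear in a small $\rho$, whereas mutual information is quadratic. This is why the familiar sparsity condition involves $\sqrt n$.

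We obtain three further results.

- The same boundary holds for an arbitrary hypothesis about a fixed number of coefficients, when $c=0$.
- One test is valid in finite samples with no condition on the design or the response. When $\log n=o(\log p)$, it attains the minimax power, including the exact dependence on the $\ell_2$-norm.
- The principle extends beyond Gaussian linear models. For a discrete feature and response, the smallest model that makes a conditional dependence untestable has log-size $nC+O(\sqrt n)$, where $C$ is the conditional common information.

### 1.1 Existing literature

Debiasing and double selection give efficient inference when the sparsity is $o(\sqrt n/\log p)$ (Zhang and Zhang, 2014; van de Geer et al., 2014; Belloni et al., 2014). Lower bounds of order $sn^{-1}\log p$ are due to Ren et al. (2015), Cai and Guo (2017), Javanmard and Montanari (2018) and BFZ. Recent work treats general loadings (Xie and Huang, 2026), fully dense proportional models (Lu, 2026) and general nuisance classes (Gu et al., 2026; Gu, 2026; Hu and Simchi-Levi, 2026). Outside the root-$n$ regime, their optimality results concern orders of magnitude.

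Sharp constants are known for the global null. Our function $\kappa$ is the sparse detection boundary of Ingster (1997) and Donoho and Jin (2004), which Ingster, Tsybakov and Verzelen (2010) carried over to regression. For independent columns and $s\log p=o(n)$, our Lemma 2 is essentially their lower bound under unknown variance. Fan, Shao and Zhou (2018) study the largest spurious correlation that $s$ columns can produce.

Common information and soft covering originate with Wyner (1975). The Gaussian formula is due to Xu, Liu and Chen (2016), and our Lemma 4 is a matrix version of its relaxation by Sula and Gastpar (2019). Kocaoglu et al. (2020) use the related notion of common entropy to look for simple latent confounders. We are not aware of an earlier link between common information and the limits of high-dimensional testing.

### 1.2 Organization of the paper

Section 2 sets up the problem. Sections 3 and 4 give the lower and upper bounds. Section 5 treats minimax power and the $\ell_2$-norm, and Section 6 treats general conditional independence. Section 7 describes what remains open. The proofs are in Appendices A–E.

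## 2. Problem setup

### 2.1 Notation

Fix $\alpha\in(0,1/2)$, and let $z_\alpha$ be the upper $\alpha$-quantile of the standard normal distribution function $\Phi$. Write

$$
G_n(x)=\Phi(\sqrt n\,x_+-z_\alpha),\qquad K=s\log p,
$$

so that $G_n(x)=\alpha$ for $x\le0$. Limits are taken as $n,p\to\infty$, with $1\le s\le p$. Parameters and hypotheses may depend on $n$, so statements about sequences are uniform statements. The number $\epsilon\in(0,1)$ is arbitrary but fixed.

The norm $\|\cdot\|$ is Euclidean for vectors and spectral for matrices. Column $j$ of $\mathbf W$ is $\mathbf W_j$, and $\mathbf W_S$ collects the columns in $S$. Sample correlations are uncentered. Define

$$
\kappa(c)=\sup_{0<t\le1}\left\{\frac1{1+t}-\frac ct\right\}
=\begin{cases}(1-\sqrt c)^2,&0\le c\le1/4,\\ 1/2-c,&1/4<c<1/2.\end{cases} \tag{3}
$$

We use the standard fact that, for i.i.d. $\mathcal N(0,\Sigma)$ rows and $K=o(n)$,

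$$
\max_{|S|\le2s}\left\|\Sigma_{SS}^{-1/2}(\mathbf W_S^\top\mathbf W_S/n)\Sigma_{SS}^{-1/2}-I\right\|=O_P(\sqrt{K/n}). \tag{4}
$$

### 2.2 The power envelope and common information

In (1), let $\beta\in\mathbb R^d$ with $d$ fixed. The rows of $\mathbf W$, $\mathbf V$ and $\boldsymbol\varepsilon$ are independent, with laws $\mathcal N(0,\Sigma)$, $\mathcal N(0,\Gamma)$ and $\mathcal N(0,\sigma^2)$. Let $\|\pi\|_0$ count the nonzero rows of $\pi\in\mathbb R^{p\times d}$. For $d=1$ we write $\Gamma=\sigma_V^2$, and $\|\pi\|_0$ is the number of nonzero off-diagonal entries in the feature's row of the precision matrix.

Fix a sequence $\lambda_n\ge1$ with $\lambda_n=p^{o(1)}$. Let $\Theta$ consist of all $\theta=(\beta,\gamma,\pi,\Sigma,\Gamma,\sigma)$ such that $\sigma>0$, $\Sigma$ and $\Gamma$ are positive definite, and the correlation matrix of the controls has norm at most $\lambda_n$. The vector $\gamma$ is unrestricted. For a nonempty set $\mathcal B\subset\mathbb R^d$, the null hypothesis is

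$$
\Theta(s,\mathcal B)=\{\theta\in\Theta:\ \beta\in\mathcal B,\ \|\pi\|_0\le s\}.
$$

**Definition 1.** The *power envelope* $\mathcal P(\theta,\mathcal B)$ is the supremum of $\mathbb E_\theta\psi$ over tests $\psi$ of level $\alpha$ on $\Theta(s,\mathcal B)$.

A set of alternatives is uniformly non-testable in the sense of BFZ when the envelope tends to $\alpha$ uniformly on it.

**Definition 2** (Wyner, 1975). The *common information* of $(Z,Y)$ is the infimum of the mutual information $I(U;(Z,Y))$ over all $U$ given which $Z$ and $Y$ are independent.

For a Gaussian vector and a Gaussian scalar with multiple correlation $\rho$, it equals $\operatorname{artanh}\rho$. The common information of $Z$ and $y-b^\top Z$, given the controls, is therefore

$$
C(\theta,b)=\operatorname{arsinh}\frac{\|\Gamma^{1/2}(\beta-b)\|}{\sigma}.
$$

We put $C(\theta,\mathcal B)=\inf_{b\in\mathcal B}C(\theta,b)$. The proofs of Theorems 1–4 use only this explicit expression.

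## 3. Lower bound

**Theorem 1.** *Suppose $\log s/\log p\to c\in[0,1/2)$. For every $\mathcal B$ and every $\theta\in\Theta$ with $s_0=\|\pi\|_0\le s$,*

$$
\mathcal P(\theta,\mathcal B)\le G_n\left(C(\theta,\mathcal B)-(1-\epsilon)\kappa(c)\frac{(s-s_0)\log p}{n}\right)+o(1).
$$

In particular, the alternatives with $nC(\theta,\mathcal B)\le(1-\epsilon)\kappa(c)(s-s_0)\log p$ are uniformly non-testable. BFZ prove uniform non-testability for uncorrelated controls, bounded parameters and $s\log p\le n/4$. Theorem 1 needs none of these restrictions.

The proof builds a confounder from the controls one column at a time. Each column absorbs the same amount of information, just below what can be detected. This forces geometrically varying coefficients, as in sparse superposition codes (Joseph and Barron, 2014).

The least favorable null points share $\Sigma$ with $\theta$. When $\theta$ is bounded and $C(\theta,\mathcal B)\to0$, they lie within $o(1)$ of $\theta$ with prior probability tending to one. The bound then also holds in the interior of the bounded parameter space of BFZ.

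## 4. Upper bound

### 4.1 Attaining the envelope

**Theorem 2.** *(a) If $s=o(n)$, then for every $\theta\in\Theta$ and $b\in\mathbb R^d$,*

$$
\mathcal P(\theta,\{b\})\ge G_n\big(C(\theta,b)-(1+\epsilon)K/n\big)-o(1).
$$

*For arbitrary $\mathcal B$, we have $\mathcal P(\theta,\mathcal B)\to1$ whenever $\sqrt n\{C(\theta,\mathcal B)-(1+\epsilon)K/n\}\to\infty$.*

*(b) Suppose $\log s/\log p\to c\in(0,1/2)$ and $K=o(n)$. If $\theta$ has $\Sigma=I$ and $\|\pi\|_0=o(s)$, then*

$$
\mathcal P(\theta,\{b\})\ge G_n\big(C(\theta,b)-(1+\epsilon)\kappa(c)K/n\big)-o(1).
$$

The test in (a) rejects only if the feature stays significant for every choice of $s$ controls. This is the idea of Leamer's (1983) extreme bounds analysis. It looks conservative, but for $c=0$ it cannot be improved. In (b), the condition $\Sigma=I$ concerns only the alternative. The covariance is unknown under the null.

**Corollary 1.** *Let $\|\pi\|_0=o(s)$ and $\log s/\log p\to c$. Assume either that $c=0$ and $s=o(n)$, or that $0<c<1/2$, $K=o(n)$ and $\Sigma=I$. Then*

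$$
\mathcal P(\theta,\{b\})=G_n\big(C(\theta,b)-(\kappa(c)+o(1))K/n\big)+o(1).
$$

This follows from Theorems 1 and 2 by letting $\epsilon$ decrease slowly to zero. It gives (2). In the critical regime $K/\sqrt n\to a$ and $\sqrt n|\rho|\to h$, the best power tends to

$$
\Phi\big((h-\kappa(c)a)_+-z_\alpha\big).
$$

For $c=0$, the two theorems also locate the boundary for any set $\mathcal B$, convex or not. If $K\gg\sqrt n$, $s=o(n)$ and $\|\pi\|_0=o(s)$, the envelope jumps from $\alpha$ to $1$ as

$$
\inf_{b\in\mathcal B}\|\Gamma^{1/2}(\beta-b)\|\quad\text{crosses}\quad\sigma\sinh\{(1+o(1))K/n\}.
$$

### 4.2 One test for every design and every response

As is usual for a power envelope, the tests in Theorem 2 depend on the alternative. We now construct one that does not.

Let $d=1$ and test $\beta=0$ against $\beta>0$. Another null value $b$ is handled by replacing $\mathbf y$ with $\mathbf y-b\mathbf Z$. We assume only that

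$$
\mathbf Z=\mathbf W\pi+\mathbf V,\qquad \mathbf y=\beta\mathbf V+\xi,\qquad \mathbf V\sim\mathcal N(0,\sigma_V^2I_n), \tag{5}
$$

where $\mathbf W$ is any fixed matrix and $\xi$ is any fixed vector. By conditioning, (5) covers (1). It also covers nonlinear dependence of the response on the controls, with arbitrary errors independent of $\mathbf V$. Put

$$
\bar\rho=\frac{\beta\sigma_V}{(\beta^2\sigma_V^2+\|\xi\|^2/n)^{1/2}}.
$$

The difficulty is that $\xi$ may be much more correlated with the controls than noise would be, and regressing this correlation out also removes signal. We instead move $\mathbf y$ to a vector that looks like noise, using a map that nearly preserves volume per dimension.

Fix $1\le s_1\le s<n/2$. Below, $S$ and $T$ range over subsets of $\{1,\dots,p\}$ of sizes $s$ and $s_1$. Let $P_A$ project onto the span of $\mathbf W_A$, and let $Q_{A,B}=P_{A\cup B}-P_A$. With $g\sim\mathcal N(0,I_n)$, define the seminorms

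$$
N(h)=\max_{|A|\le2s}\|P_Ah\|,\qquad \Psi(h)=\Psi_1(h)+\Psi_2(h),
$$

$$
\Psi_1(h)=\max_S\mathbb E\max_T|\langle g,Q_{S,T}h\rangle|,\qquad
\Psi_2(h)=\max_T\mathbb E\max_S|\langle g,Q_{T,S}h\rangle|.
$$

Let $N_*$ and $\Psi_*$ be the $0.9$-quantiles of $N(h)$ and $\Psi(h)$ for $h\sim\mathcal N(0,I_n)$. The convex body

$$
\mathcal K=\{h:\ \|h\|\le\sqrt n,\ N(h)\le N_*,\ \Psi(h)\le\Psi_*\}
$$

has Gaussian measure at least $0.3$.

Let $\omega=(K/n)^{1/5}$, and let $\mathcal D$ be the centered ball of radius $(1+2\omega)\sqrt n$. By Brenier (1991), there is a convex function $\varphi$ whose gradient carries the uniform law on $\mathcal D$ to the uniform law on $\mathcal K$. By McCann (1997, Section 4), its Alexandrov Hessian satisfies

$$
\det\nabla^2\varphi=\operatorname{vol}(\mathcal K)/\operatorname{vol}(\mathcal D)\quad\text{almost everywhere on }\mathcal D. \tag{6}
$$

Extend $\varphi$ to $\mathbb R^n$ as the supremum of its tangent planes with slopes in $\mathcal K$. Then $\nabla\varphi\in\mathcal K$ almost everywhere.

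Draw $\zeta\sim\mathcal N(0,I_n)$ and $U\sim\mathrm{Unif}[0,1]$ independently. Let $\hat\tau$ be $\|\mathbf y\|/\sqrt n$ rounded up to the grid $\{e^{\omega(j+U)}:j\in\mathbb Z\}$, with $\hat\tau=1$ if $\mathbf y=0$. Set

$$
h=\nabla\varphi(\mathbf y/\hat\tau+\omega\zeta),\qquad
M_S(z)=\max_T\frac{\langle P_{S\cup T}^\perp z,h\rangle}{\|P_{S\cup T}^\perp z\|}.
$$

Let $m_S$ be the upper $\alpha$-quantile of $M_S(g)$, with $h$ held fixed. The test is

$$
\psi_*=\mathbf 1\{M_S(\mathbf Z)>m_S\text{ for every }S\}.
$$

**Theorem 3.** *Consider model (5).*

*(a) If $\beta=0$ and $\|\pi\|_0\le s$, then $\mathbb E\psi_*\le\alpha$.*

*(b) Let $K=o(n)$ and $x=(\Psi_*+\epsilon K)/n$. If $\|\pi\|_0\le s_1$ and $\bar\rho\ge x$, then $\mathbb E\psi_*\ge G_n(\bar\rho-x)-o(1)$.*

*(c) For every design, $\Psi_*\le(1+o(1))(\sqrt s+\sqrt{s_1})^2\log p$.*

*(d) Suppose the rows of $\mathbf W$ are i.i.d. $\mathcal N(0,\Sigma)$, with eigenvalues of $\Sigma$ in a fixed interval $[1/M,M]$. If $\log s=o(\log p)$ and $K=o(n)$, then $\Psi_*\le(1+o_P(1))(s+s_1)\log p$.*

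The test uses no eigenvalue or norm bounds. For $c=0$, $K=o(n)$ and $s_1=o(s)$, it attains the envelope (2) wherever $\bar\rho$ and $\rho$ are asymptotically equal. The step that prevents a loss of signal applies the arithmetic–geometric mean inequality to (6). It is borrowed from Gromov's (1986) proof of the isoperimetric inequality.

## 5. Connections to minimax testing and the impact of the $\ell_2$-norm

Let $d=1$, and let $\widetilde\Theta(s)$ be the parameter space of BFZ. It requires that the covariance matrix of $(Z,W)$ have eigenvalues in $[1/M,M]$, and that

$$
0\le\sigma\le M_1,\qquad \beta^2+\|\gamma\|^2\le M_2^2,\qquad \|\pi\|_0\le s.
$$

Here $M>1$ is fixed. The bounds $M_1\ge0$ and $M_2>0$ may vary with $n$, subject to $M_1=O(M_2)$. Put $\mathsf L=\{M(M_1^2+MM_2^2)\}^{1/2}$.

**Theorem 4.** *Suppose $\log n=o(\log p)$, $K=o(n)$, $1\le s_1\le s$ and $0<x_n\to0$. With the supremum over tests of level $\alpha$ on $\{\theta\in\widetilde\Theta(s):\beta=0\}$,*

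$$
\sup_\psi\ \inf_{\theta\in\widetilde\Theta(s_1):\ \beta\ge\mathsf Lx_n}\mathbb E_\theta\psi
=G_n\left(x_n-(1+o(1))\frac{(s+s_1)\log p}{n}\right)+o(1).
$$

*The value is attained by $\psi_*$ above the boundary and by a coin toss below it.*

For $s_1=s$, the separation needed for power $1-\delta>\alpha$ is asymptotic to

$$
\mathsf L\left(\frac{2s\log p}{n}+\frac{z_\alpha+z_\delta}{\sqrt n}\right).
$$

The factor 2 is absent from the envelope. It appears because the null can hide a confounder that creates correlation, while the alternative can hide one that removes it.

For fixed $M_1$, BFZ place the minimax length of a confidence interval between the orders $M_2n^{-1/2}+K/n$ and $M_2(n^{-1/2}+K/n)$. They ask for the exact dependence on $M_2$. In the regime of Theorem 4 the larger order is correct, even without noise. Indeed, an honest interval of maximal expected length $\ell$ gives a test with power at least $1-\alpha-\ell/(\mathsf Lx_n)$. Taking $x_n=K/n+z_\alpha/\sqrt n$ yields $\ell\ge(1/2-\alpha-o(1))\mathsf Lx_n$.

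## 6. Conditional independence beyond linear models

Shah and Peters (2020) showed that, with continuous controls and no restriction on the model, conditional independence is untestable. We now measure how much model uncertainty this takes.

Let $Z$ and $Y$ take finitely many values, and let $W\in\mathbb R^p$. A *model* is a finite set $\mathcal Q$ of conditional laws $q(z\mid w)$. The null $H_0(\mathcal Q)$ consists of all distributions under which $Z$ and $Y$ are independent given $W$ and the law of $Z$ given $W$ belongs to $\mathcal Q$. The law of $(Y,W)$ is unrestricted.

Consider an alternative $P$ whose conditional probabilities satisfy $P_w(z,y)\ge p_0>0$. Let $C(P)$ be the common information of $P_w$, averaged over $w$. We observe $n$ independent triples.

**Theorem 5.** *For $\delta\in(0,1)$, there is a constant $A=A(p_0,\alpha,\delta)$ such that the following hold for all $n$.*

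*(a) For every model with $\log|\mathcal Q|\le nC(P)-A\sqrt n$, some level-$\alpha$ test of $H_0(\mathcal Q)$ has power at least $1-\delta$ against $P$.*

*(b) If $W$ has no atoms under $P$, there is a model with $\log|\mathcal Q|\le nC(P)+A\sqrt n$ for which every level-$\alpha$ test has power at most $\alpha+\delta$ against $P$.*

Part (b) applies Wyner's soft covering on a fine partition of the controls. Part (a) is a testing counterpart of the strong converse for common information (see Yu and Tan, 2018).

## 7. Discussion

Testability is decided by comparing the information needed to explain a dependence away with the information that the null model can conceal.

The results have limits. For polynomial sparsity, the envelope is matched only at alternatives with uncorrelated controls. At an individual alternative whose sparsity is proportional to $s$, Theorems 1 and 2 leave a gap. The range $s\ge\sqrt p$ is not treated. The tests search over subsets, and $\psi_*$ also requires a transport map. We do not know whether the same power is attainable in polynomial time.

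## Appendix A. Proof of Theorem 1

### A.1 Auxiliary results

In Lemmas 1 and 2, the rows of $\mathbf W$ are i.i.d. $\mathcal N(0,R)$, where $R$ has unit diagonal and $\|R\|\le\lambda$.

**Lemma 1.** *For square-integrable functions $F_j$, $\operatorname{Var}\sum_jF_j(\mathbf W_j)\le\lambda\sum_j\operatorname{Var}F_j(\mathbf W_j)$.*

*Proof.* Let $F_{j,k}$ be the Hermite component of $F_j$ of degree $k$. The variance equals $\sum_{k\ge1}\sum_{j,l}R_{jl}^k\langle F_{j,k},F_{l,k}\rangle$. Schur's product theorem gives $(\lambda I-R)\circ R^{\circ(k-1)}\succeq0$, that is, $R^{\circ k}\preceq\lambda I$. ∎

**Lemma 2.** *Let $\lambda=p^{o(1)}$, $1\le m\le p^{c+o(1)}$ with $c<1/2$, and $0\le nu\le(1-\epsilon)\kappa(c)m\log p$. Let $x\sim\mathcal N(0,I_n)$ be independent of $\mathbf W$. There is a random $a\in\mathbb R^p$, independent of $(\mathbf W,x)$, with $\|a\|_0\le m$ and $\mathbb P(\|a\|^2\le2u)\to1$, such that*

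$$
\mathrm{TV}\big\{(\mathbf W,\ \mathbf Wa+e^{-u}x),\ (\mathbf W,x)\big\}\to0.
$$

*Proof.* Put $r^2=1-e^{-2u/m}$, and let $J_1,\dots,J_m$ be independent uniform column indices. Define $x_0=x$ and

$$
x_j=e^{-u/m}x_{j-1}+r\mathbf W_{J_j}.
$$

Then $x_m=\mathbf Wa+e^{-u}x$ for a vector $a$ supported on the chosen indices. These are distinct with probability at least $1-m^2/p$, in which case $\|a\|^2=1-e^{-2u}\le2u$.

The pairs $(\mathbf W,x_j)$ form a homogeneous Markov chain. By the triangle inequality and data processing, the distance in the lemma is at most $m\Delta$, where $\Delta$ is the distance after one step.

The density of $(\mathbf W,x_1)$ relative to $(\mathbf W,x_0)$ is $p^{-1}\sum_jL_j$, where $L_j$ is the density of $\mathcal N(r\mathbf W_j,(1-r^2)I_n)$ relative to $\mathcal N(0,I_n)$ at $x$. We have $\mathbb E(L_j\mid x)=1$. Put

$$
D=\frac{p}{\lambda m},\qquad \tilde L_j=\min(L_j,D),\qquad \delta=\mathbb E\{L_1\min(L_1/D,1)\}.
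$$

Then $\mathbb E(L_j-\tilde L_j)\le\delta$ and $\mathbb E\tilde L_j^2\le D\delta$. Applying Lemma 1 to the $\tilde L_j$, conditionally on $x$, gives

$$
2\Delta=\mathbb E\Big|p^{-1}\sum_jL_j-1\Big|\le2\delta+\sqrt{\lambda D\delta/p}=2\delta+\sqrt{\delta/m}.
$$

It remains to show that $m\delta\to0$.

Under the law with density $L_1$, the variable $\log L_1$ is distributed as $nu/m+\frac r2\sum_{i\le n}(g_i^2-g_i'^2)$, for independent standard normals $g_i,g_i'$. For $0<t\le1$, therefore,

$$
\delta\le D^{-t}\mathbb EL_1^{1+t}=D^{-t}e^{tnu/m}(1-t^2r^2)^{-n/2}\le D^{-t}e^{(t+t^2)nu/m}.
$$

The last step uses $1-t^2r^2\ge(1-r^2)^{t^2}$. Hence

$$
\frac{\log(m\delta)}{\log p}\le t(1+t)\left\{(1-\epsilon)\kappa(c)-\frac1{1+t}+\frac ct\right\}+o(1).
$$

By (3), the term in braces is negative for a suitable fixed $t$. ∎

**Lemma 3.** *Let $w=w_n\ge0$. A test of level $\alpha+o(1)$ for $\mathcal N(0,e^{-w}I_n)\otimes\mathcal N(0,e^wI_n)$ has power at most $G_n(w)+o(1)$ against $\mathcal N(0,I_{2n})$.*

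*Proof.* Pass to a subsequence along which $\sqrt n\,w\to h$. The case $h=\infty$ is trivial. Otherwise, the log-likelihood ratio at $(\mathbf A,\mathbf B)$ is

$$
\tfrac12(e^w-1)\|\mathbf A\|^2+\tfrac12(e^{-w}-1)\|\mathbf B\|^2.
$$

It converges to $\mathcal N(-h^2/2,h^2)$ under the null and to $\mathcal N(h^2/2,h^2)$ under the alternative. Apply the Neyman–Pearson lemma. ∎

### A.2 Proof of the theorem

Choose $b\in\mathcal B$ with $C:=C(\theta,b)\le C(\theta,\mathcal B)+1/n$. If $b=\beta$, then $\theta$ is a null point and there is nothing to prove.

Otherwise put $v=\beta-b$. For one observation, let $X_1$ and $X_2$ be $v^\top V$ and $v^\top V+\varepsilon$, each scaled to unit variance. Their correlation is $\rho=\tanh C$. For a fixed vector $f$ and a number $\tau>0$,

$$
Z=\pi^\top W+fX_1+V^\perp,\qquad y-b^\top Z=(\gamma+\pi v)^\top W+\tau X_2, \tag{7}
$$

where $V^\perp$ is independent of $(W,X_1,X_2)$. For independent standard normals $A$ and $B$,

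$$
X_1=\sqrt{\tfrac{1+\rho}2}\,A+\sqrt{\tfrac{1-\rho}2}\,B,\qquad
X_2=\sqrt{\tfrac{1+\rho}2}\,A-\sqrt{\tfrac{1-\rho}2}\,B.
$$

Let $m=s-s_0$, $u=\min\{C,(1-\epsilon)\kappa(c)m\log p/n\}$ and $w=C-u$. Let $\bar W$ denote the standardized controls. Draw $a$ from Lemma 2, with $a=0$ if $m=0$. Define $\theta_a$ by replacing $(A,B)$ in (7) with

$$
\big(e^{-w/2}(a^\top\bar W+e^{-u}A),\ e^{w/2}B\big).
$$

Since $e^{2C}=(1+\rho)/(1-\rho)$, the covariance of $X_1$ and $X_2$ given $W$ becomes

$$
\tfrac{1+\rho}2e^{-w-2u}-\tfrac{1-\rho}2e^w=0.
$$

Thus $y-b^\top Z$ is independent of $Z$ given $W$. The regression of $Z$ on $W$ has at most $s_0+m=s$ nonzero rows. Hence $\theta_a\in\Theta(s,\mathcal B)$.

By Lemma 2, the mixture over $a$ of the laws of the sample is within $o(1)$ in total variation of the law obtained by replacing $(A,B)$ with $(e^{-w/2}A,e^{w/2}B)$. Every valid test has level $\alpha+o(1)$ under the latter law. By Lemma 3, its power at $\theta$ is at most $G_n(w)+o(1)$. ∎

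## Appendix B. Proof of Theorem 2

### B.1 Auxiliary results

For a positive definite $2\times2$ matrix $H$, write $z(H)=\operatorname{artanh}(H_{12}/\sqrt{H_{11}H_{22}})$.

**Lemma 4.** *If $0\prec H'\preceq H$, then $z(H')\ge z(H)-\frac12\log(\det H/\det H')$.*

*Proof.* Rescale so that $H$ has unit diagonal and correlation $\rho$. Let $H'$ have diagonal entries $a^2,b^2$ and correlation $\rho'$. Evaluating both quadratic forms at $(1,-1)/\sqrt2$ gives

$$
ab(1-\rho')\le(a^2+b^2)/2-ab\rho'\le1-\rho.
$$

The claim follows from $z(H')=\frac12\log\det H'-\log\{ab(1-\rho')\}$ and $z(H)=\frac12\log\det H-\log(1-\rho)$. ∎

We also need Fisher's approximation, uniformly in the correlation. For $n$ centered Gaussian pairs with correlation $\tanh C$ and sample correlation $\tanh\hat C$, regressing one variable on the other gives

$$
\sinh\hat C=(\chi_n\sinh C+g)/\chi_{n-1}, \tag{8}
$$

with independent $\chi_n$, $\chi_{n-1}$ and $g\sim\mathcal N(0,1)$. Thus $\hat C$ is stochastically increasing in $C$.

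Since $\tanh^2C+\cosh^{-2}C=1$, the variable $\sqrt n(\sinh\hat C-\sinh C)/\cosh C$ is asymptotically standard normal. As $|\sinh''|\le\sinh'$, the delta method gives $\sqrt n(\hat C-C)\Rightarrow\mathcal N(0,1)$ uniformly in $C$.

### B.2 Proof of part (a)

Put $k=s+d+1$. For each $S$ of size $s$, choose a $k$-dimensional subspace, depending only on $\mathbf W$, that contains the columns of $\mathbf W_S$, $\mathbf W\pi$ and $\mathbf W\gamma$. Here $\pi$ and $\gamma$ belong to the alternative. Let $\Pi_S$ project onto its orthogonal complement, and let $r_S(v,b)$ be the cosine between $\Pi_S\mathbf Zv$ and $\Pi_S(\mathbf y-\mathbf Zb)$.

*Level.* At a null point with coefficient $b$ and support contained in $S$, the matrix $\Pi_S\mathbf Z$ is a projection of Gaussian noise that is independent of $(\mathbf W,\mathbf y-\mathbf Zb)$. So for fixed $v\ne0$, $r_S(v,b)$ is distributed as one coordinate of a uniform unit vector in $\mathbb R^{n-k}$. Likewise, $\max_vr_S(v,b)$ is distributed as the norm of $d$ coordinates. Their upper $\alpha$-quantiles are $q_n=(z_\alpha+o(1))/\sqrt n$ and $q_n'=O(n^{-1/2})$. The rejection regions

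$$
\min_Sr_S(\beta-b,b)>q_n,\qquad \inf_{b\in\mathcal B}\min_S\max_vr_S(v,b)>q_n'
$$

therefore have level $\alpha$ for $\{b\}$ and $\mathcal B$ respectively. The case $b=\beta$ is trivial.

*Power.* Under $\theta$, let $\mathbf X=(\mathbf V,\boldsymbol\varepsilon)$ and $\Lambda_S=\det(\mathbf X^\top\Pi_S\mathbf X)/\det(\mathbf X^\top\mathbf X)$. This is Wilks' statistic. It is distributed as a product of independent $\mathrm{Beta}((n-k-j+1)/2,k/2)$ variables, $1\le j\le d+1$ (Anderson, 2003, Section 8.4).

Each factor is stochastically larger than $\mathrm{Beta}(a_0,k)$, where $a_0=(n-k-d)/2$. For $0<t<a_0$, the $(-t)$th moment of that law is

$$
\prod_{i=0}^{k-1}\frac{a_0+i}{a_0+i-t}\le(1-t/a_0)^{-k}.
$$

Take $t=(1-\epsilon/4)a_0$ and $x=(1+\epsilon)K/n$. Then

$$
\mathbb P\big(\max_S\tfrac12\log\Lambda_S^{-1}>x\big)\le p^s(4/\epsilon)^{k(d+1)}e^{-2tx}\to0.
$$

The eigenvalues of $\mathbf X^\top\Pi_S\mathbf X$ relative to $\mathbf X^\top\mathbf X$ lie in $(0,1]$. By interlacing, the determinant ratio on any two-dimensional subspace is at least $\Lambda_S$. Lemma 4 now shows that, with probability tending to one,

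$$
\operatorname{artanh}r_S(\beta-b,b)\ge\hat C_b-x\quad\text{for all }S\text{ and all }b\ne\beta.
$$

Here $\tanh\hat C_b$ is the sample correlation of $\mathbf Vv$ and $\mathbf Vv+\boldsymbol\varepsilon$, with $v=\beta-b$. Fisher's approximation proves the first claim. A coin toss covers the case $C(\theta,b)\le x$.

Since $d$ is fixed, the terms in (8) satisfy $\chi_n=\sqrt n+O_P(1)$, $\chi_{n-1}=\sqrt n+O_P(1)$ and $g=O_P(1)$ simultaneously for all $v$. Hence $\sup_b|\hat C_b-C(\theta,b)|=O_P(n^{-1/2})$, which proves the second claim. ∎

### B.3 Proof of part (b)

Assume $b\ne\beta$. The variables $X_1$ and $X_2$ of Appendix A are fixed multiples of $v^\top(Z-\pi^\top W)$ and $y-b^\top Z-(\gamma+\pi v)^\top W$. Use these expressions to define them as statistics, and put $X=X_1+X_2$.

Let $t_j$ be the $t$-statistic for regressing $\mathbf W_j$ on the sample vector $\mathbf X$. Write $\kappa=\kappa(c)$ and $q=\min(4\kappa,1)$. Then

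$$
\kappa<q,\qquad c-(\sqrt q-\sqrt\kappa)^2=(1-q)/2. \tag{9}
$$

Choose $t_*$ so that a central $t_{n-1}$ variable exceeds $t_*$ in absolute value with probability $p^{-q}$. Since $\log p=o(n)$, we have $t_*^2=(2+o(1))q\log p$. Let $\mathcal E$ be the event that:

1. the sample second moments of $X_1$ and $X_2$ are within $(K/n)^{1/3}$ of one, and $\max_{|S|\le2s}\|\mathbf W_S^\top\mathbf W_S/n-I\|\le(K/n)^{1/3}$;
2. $\max_j|t_j|\le2\sqrt{\log p}$;
3. $H:=\#\{j:|t_j|>t_*\}\le p^{1-q}+p^{(1-q)/2}\log p$.

Put $x=(1+\epsilon)\kappa K/n$. Reject if $\mathcal E$ holds and the sample correlation of $(X_1,X_2)$ exceeds its upper $\alpha$-quantile under true correlation $\tanh x$.

Under $\theta$, the $t_j$ are independent central $t$ variables. So $\mathbb P_\theta(\mathcal E)\to1$, by (4), a union bound and Chebyshev's inequality. Fisher's approximation gives the claimed power when $C(\theta,b)\ge x$. A coin toss gives it otherwise.

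At a null point where $\operatorname{corr}(X_1,X_2)\le\tanh x$, the rejection probability is at most $\alpha$ by (8). We show that $\mathbb P(\mathcal E)\to0$ uniformly over the remaining null points. Suppose instead that it stays bounded away from zero along a sequence $\theta'$.

Let $S$ be the union of the supports of $\pi$ and $\pi'$, so $|S|\le(1+o(1))s$. Let $r_j=\operatorname{corr}(W_j,X)$. Given $\mathbf X$, the statistic $t_j$ is noncentral $t_{n-1}$, with noncentrality $\chi r_j/(1-r_j^2)^{1/2}$, where $\chi=\|\mathbf X\|/\operatorname{sd}(X)=(1+o_P(1))\sqrt n$. Conditions 1 and 2, together with (4), force

$$
\operatorname{Var}X_i\to1,\qquad\|\Sigma'_{SS}-I\|\to0,\qquad n\max_jr_j^2\le5\log p\ \text{ for large }n.
$$

Under $\theta'$, $X_1$ is a linear function of $W_S$ plus noise independent of $(W,X_2)$. With $u_i=\operatorname{Cov}(W_S,X_i)$,

$$
\operatorname{Cov}(X_1,X_2)=u_1^\top\Sigma_{SS}'^{-1}u_2\le\tfrac14(u_1+u_2)^\top\Sigma_{SS}'^{-1}(u_1+u_2)\le\frac{1+o(1)}4\operatorname{Var}(X)\sum_{j\in S}r_j^2.
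$$

The left side is positive and the right side tends to zero, so $\operatorname{Var}X\to2$. It follows that

$$
n\sum_{j\in S}r_j^2\ge(2-o(1))(1+\epsilon)\kappa K.
$$

Put $\kappa'=(1+\epsilon/2)\kappa$. Since $nr_j^2\le5\log p$ for every $j$, at least $\epsilon\kappa s/6$ indices satisfy $nr_j^2\ge2\kappa'\log p$.

Condition on $\mathbf X$, with $\chi=(1+o(1))\sqrt n$. Each of these indices is counted in $H$ with probability at least $p^{-(\sqrt q-\sqrt{\kappa'})_+^2-o(1)}$. Every other index is counted with probability at least $p^{-q}$. By (9), for some fixed $c'>0$,

$$
\mathbb E(H\mid\mathbf X)\ge p^{1-q}+p^{(1-q)/2+c'}.
$$

The conditional correlation matrix of $W$ given $X$ has norm at most $\lambda_n/(1-\max_jr_j^2)\le2\lambda_n$. Lemma 1 gives $\operatorname{Var}(H\mid\mathbf X)\le2\lambda_n\mathbb E(H\mid\mathbf X)$. By Chebyshev's inequality, condition 3 fails with probability tending to one, a contradiction. The test therefore has level $\alpha$ for large $n$. ∎

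## Appendix C. Proof of Theorem 3

**Part (a).** If $\beta=0$, then $h$ is independent of $\mathbf V$. For $S$ containing the support of $\pi$, we have $M_S(\mathbf Z)=M_S(\mathbf V/\sigma_V)$. This exceeds $m_S$ with probability at most $\alpha$.

**Part (c).** Write $K_1=s_1\log p$ and fix $t\in(0,1)$. Jensen's inequality gives

$$
\mathbb E_g\max_T|\langle g,Q_{S,T}h\rangle|\le t^{-1}\log\Big(2\sum_Te^{t^2\|Q_{S,T}h\|^2/2}\Big). \tag{10}
$$

For standard Gaussian $h$ and a projection $Q$ of rank at most $2s$,

$$
\mathbb Ee^{t^2\|Qh\|^2/2}\le(1-t^2)^{-s}=e^{o(K)}. \tag{11}
$$

A union bound shows that $N(h)=O_P(\sqrt K)$ and $N_*=O(\sqrt K)$.

By Markov's inequality, with probability tending to one,

$$
\sum_{S,T}e^{t^2\|Q_{S,T}h\|^2/2}\le e^{K+K_1+o(K)},
$$

and likewise for $Q_{T,S}$. The analogue of (10) gives $\Psi_2(h)\le(K+K_1+o(K))/t$.

For $\Psi_1$, put $a=K_1/K$ and use (10) with $t\sqrt a$ in place of $t$. By Hölder's inequality, the sum there is at most

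$$
\exp\{(1-a)K_1+a(K+K_1+o(K))\}=e^{(2+o(1))K_1}.
$$

So $\Psi_1(h)\le(2+o(1))\sqrt{KK_1}/t$. Letting $t\uparrow1$ proves (c).

**Part (d).** Join $j$ and $l$ by an edge when $|\Sigma_{jl}|>1/K$. Each vertex has degree at most $M^2K^2$. Given $S$ and $T$, let $A$ be the union of the connected components of $S\cup T$ that meet $T$. Let $B=(S\cup T)\setminus A$, which is a subset of $S$.

There is no edge between $A$ and $B$, so $\|\Sigma_{AB}\|\le2s/K\to0$. By (4), on an event of probability tending to one, the cosine between the spans of $\mathbf W_A$ and $\mathbf W_B$ is at most some $\delta_n\to0$, uniformly in $S$ and $T$.

For vectors $a$ and $b$ in these two spans, $\|a+b\|^2\ge(1-\delta_n)(\|a\|^2+\|b\|^2)$. By Cauchy–Schwarz, $(1-\delta_n)\|P_{A\cup B}h\|^2\le\|P_Ah\|^2+\|P_Bh\|^2$. Hence

$$
\|Q_{S,T}h\|^2\le\|P_{A\cup B}h\|^2-\|P_Bh\|^2\le\|P_Ah\|^2+\delta_nN(h)^2.
$$

The set $A$ is obtained from $T$ by adding at most $s$ adjacent vertices, one at a time. The number of possible pairs $(T,A)$ is therefore at most

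$$
p^{s_1}(1+2sM^2K^2)^s=e^{K_1+o(K)}.
$$

Summing (11) over these pairs and using (10) gives $\Psi_1(h)\le(K_1+o_P(K))/t$. Exchanging $S$ and $T$ gives $\Psi_2(h)\le(K+o_P(K))/t$. Let $t\uparrow1$.

**Part (b).** By scale invariance, take $\sigma_V=1$. Put $\tau_0^2=\beta^2+\|\xi\|^2/n$, and let $\tau$ be $\tau_0$ rounded up to the random grid. We have $\|\mathbf y\|/\sqrt n=\tau_0(1+O_P(n^{-1/2}))$. The logarithmic grid has a uniform offset and mesh $\omega\ge n^{-1/5}$, so $\mathbb P(\hat\tau=\tau)\to1$.

We may therefore replace $\hat\tau$ by $\tau$ and condition on $U$. Set

$$
\delta=\beta/\tau=(1-o(1))\bar\rho,\qquad x_0=\xi/\tau,\qquad \eta=\delta\mathbf V+\omega\zeta,\qquad \nu^2=\delta^2+\omega^2.
$$

Then $\eta\sim\mathcal N(0,\nu^2I_n)$, $h=\nabla\varphi(x_0+\eta)$ and $\|x_0\|^2/n+\nu^2\le1+\omega^2$.

*Step 1: the divergence of the map.* For large $n$, the part of $\mathcal K$ where $\|h\|^2\ge(1-\omega)n$ has Gaussian measure at least $0.2$. Bounding the Gaussian density there gives

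$$
\operatorname{vol}(\mathcal K)\ge0.2(2\pi e^{1-\omega})^{n/2}.
$$

Also $\operatorname{vol}(\mathcal D)\le(1+2\omega)^n(2\pi e)^{n/2}$. By (6) and the arithmetic–geometric mean inequality, $\operatorname{tr}\nabla^2\varphi\ge(1-o(1))n$ almost everywhere on $\mathcal D$. The distributional Laplacian of a convex function is a nonnegative measure that dominates this trace.

*Step 2: the signal is preserved.* Let $F(t)=\mathbb E\varphi(x_0+t\eta)$ for $0<t\le1$. The norm $\|x_0+t\eta\|$ has mean at most $(1+\omega)\sqrt n$ and variance at most $2$. So $x_0+t\eta\in\mathcal D$ with probability at least $1-2/(n\omega^2)$. The heat equation and Step 1 give

$$
F'(t)\ge(1-o(1))\,t\,n\nu^2,
$$

uniformly in $t$. By convexity,

$$
\omega\langle\eta,h\rangle\ge\varphi(x_0+\eta)-\varphi(x_0+(1-\omega)\eta).
$$

The right side has mean at least $(1-o(1))\omega n\nu^2$. Since $\varphi$ is $\sqrt n$-Lipschitz, the Gaussian Poincaré inequality bounds its standard deviation by $2\nu\sqrt n$. As $\omega\nu\sqrt n\to\infty$,

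$$
\langle\eta,h\rangle\ge(1-o_P(1))n\nu^2.
$$

In particular, $\|h\|\ge(1-o_P(1))\nu\sqrt n$. Since $\nu\sqrt n\gg\sqrt K$ and $N(h)\le N_*=O(\sqrt K)$, we obtain, uniformly over $|A|\le2s$,

$$
\langle\eta,P_A^\perp h\rangle\ge(1-o_P(1))n\nu^2,\qquad \|P_A^\perp h\|=(1-o_P(1))\|h\|. \tag{12}
$$

*Step 3: the critical values.* Fix $h\in\mathcal K$. We have

$$
\langle g,P_{S\cup T}^\perp h\rangle=\langle g,P_S^\perp h\rangle-\langle g,Q_{S,T}h\rangle.
$$

The first term is centered normal with variance at most $\|h\|^2$. The maximum over $T$ of the absolute value of the second has mean at most $\Psi_1(h)$ and standard deviation at most $N_*=o(K)$. Also $\|P_{S\cup T}^\perp g\|\ge\|g\|-N(g)=(1-o_P(1))\sqrt n$. Uniformly in $S$ and $h$, therefore,

$$
\sqrt n\,m_S\le(1+o(1))\{z_\alpha\|h\|+\Psi_1(h)+o(K)\}. \tag{13}
$$

*Step 4: the power.* Write $\mathbf V=\delta\eta/\nu^2+(\omega/\nu)g$, where $g$ is standard Gaussian and independent of $\eta$, hence of $h$. Fix $T$ containing the support of $\pi$. By (12) and the argument of Step 3, simultaneously for all $S$,

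$$
\langle\mathbf Z,P_{S\cup T}^\perp h\rangle\ge(1-o_P(1))n\bar\rho+\frac\omega\nu\langle g,P_T^\perp h\rangle-\Psi_2(h)-o_P(K).
$$

Moreover, $\|P_{S\cup T}^\perp\mathbf Z\|\le\|\mathbf V\|=(1+o_P(1))\sqrt n$.

Compare this with (13), using $\Psi(h)\le\Psi_*=O(K)$ and $\|h\|\le\sqrt n$. The term $\epsilon K$ in $nx$ absorbs all errors of order $o_P(K)$. Outside an event of vanishing probability, the test thus rejects whenever

$$
\frac\omega\nu\frac{\langle g,P_T^\perp h\rangle}{\|h\|}+(1-o_P(1))\sqrt n(\bar\rho-x)>z_\alpha+o_P(1).
$$

Along a subsequence where $\sqrt n(\bar\rho-x)\to\infty$, this has probability tending to one. Along a subsequence where it is bounded, $\delta=O(K/n+n^{-1/2})=o(\omega)$. Then $\omega/\nu\to1$, and the first term is asymptotically standard normal by (12). This proves (b). ∎

## Appendix D. Proof of Theorem 4

*Attainability.* Condition on $(\mathbf W,\boldsymbol\varepsilon)$, so that (5) holds with $\xi=\mathbf W(\gamma+\beta\pi)+\boldsymbol\varepsilon$. On $\widetilde\Theta(s_1)$ we have $\sigma_V^2\ge1/M$ and $\operatorname{Var}y\le M_1^2+MM_2^2$. Thus $\beta\ge\mathsf Lx_n$ implies $\bar\rho\ge(1-o_P(1))x_n$. If $nx_n\ge(1+\epsilon)(K+K_1)$, apply parts (a), (b) and (d) of Theorem 3, with $\epsilon/2$ in place of $\epsilon$. Otherwise toss a coin.

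*Impossibility.* Rescale $y$ so that $M_2=1$. Fix $\vartheta\in(1/M,1)$ and put

$$
M'=\vartheta M,\qquad \tau^2=M_1^2+\vartheta M',\qquad C=x_n/\vartheta^2.
$$

Split $C=u_0+u_1+w$ into nonnegative terms with

$$
nu_0\le(1-\epsilon)K,\qquad nu_1\le(1-\epsilon)K_1,\qquad w=\{C-(1-\epsilon)(K+K_1)/n\}_+.
$$

Draw $a_0$ and $a_1$ from Lemma 2 with $c=0$, taking $(m,u)=(s,u_0)$ and $(s_1,u_1)$ respectively. Let $\bar W$, $A$ and $B$ be independent and standard Gaussian. Generate

$$
W=\sqrt{M'}\,\bar W,\qquad Z=\frac{A'+B'}{\sqrt{2M'}},\qquad y=\frac{\tau(A'-B')}{\sqrt2},
$$

where

$$
(A',B')=\begin{cases}
\big(e^{u_0}a_0^\top\bar W+A,\ B\big)&\text{under the null prior},\\[2pt]
\big(e^{u_0+w/2}A,\ e^{-w/2}(a_1^\top\bar W+e^{-u_1}B)\big)&\text{under the alternative prior}.
\end{cases}
$$

The first prior has $\beta=0$. The second has $\beta=\tau\sqrt{M'}\tanh C$. Since $\tau\sqrt{M'}\ge\vartheta^{3/2}\mathsf L$, this is at least $\mathsf Lx_n$ for large $n$.

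By Lemma 2, the two mixtures are within $o(1)$ of the laws with $(A',B')=(e^{u_0}A,B)$ and $(e^{u_0+w/2}A,e^{-w/2}B)$. After rescaling, Lemma 3 bounds the average power by $G_n(w)+o(1)$ for any test of level $\alpha+o(1)$ under the null mixture.

It remains to place the priors in the parameter space. With probability tending to one, both satisfy

$$
|\beta|+\|\pi\|+\|\gamma\|=o(1),\qquad \sigma_V^2=1/M'+o(1),\qquad\sigma^2=\tau^2+o(1).
$$

So every constraint holds except $\sigma\le M_1$. Reduce the noise variance to $M_1^2$, and add to $\gamma$ an independent vector

$$
\gamma'\sim\mathcal N\Big(0,\frac{\sigma^2-M_1^2}{M'p}I_p\Big).
$$

Then $\|\gamma'\|^2\to\vartheta<1$ in probability, so the norm constraint is preserved.

Given the design and the original parameters, the covariance of $\mathbf y$ changes from $\sigma^2I_n$ to $M_1^2I_n+(\sigma^2-M_1^2)\bar{\mathbf W}\bar{\mathbf W}^\top/p$. The relative change in Frobenius norm is $O_P(n/\sqrt p)=o_P(1)$. By Pinsker's inequality, each mixture changes by $o(1)$ in total variation.

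The minimax power is thus at most $G_n(w)+o(1)$. Finally let $\vartheta\uparrow1$, noting that $\sup_{n,x}|G_n(x/\vartheta^2)-G_n(x)|\to0$, and then let $\epsilon\downarrow0$. ∎

## Appendix E. Proof of Theorem 5

Let $m\le1/p_0$ be the number of pairs $(z,y)$, and let $H$ denote entropy. For a law $\mathsf p$ on these pairs, let $F(\mathsf p)$ be the maximum of $\sum_u\mu(u)H(\mathsf p_u)$ over representations $\mathsf p=\sum_u\mu(u)\mathsf p_u$ by product laws. By Carathéodory's theorem, $m+1$ components suffice and the maximum is attained. The function $F$ is concave with values in $[0,\log m]$. The common information of $\mathsf p$ is $H(\mathsf p)-F(\mathsf p)$.

The supporting functions and maximizers below are chosen to be Borel in $w$. This is possible because they range over nonempty compact sets that depend upper semicontinuously on $P_w$.

**Part (a).** Since $P_w$ is interior to the simplex, there is a function $a_w(z,y)$ with $F(\mathsf p)\le\mathbb E_{\mathsf p}a_w$ for all $\mathsf p$, and equality at $P_w$. Point masses show that $a_w\ge0$. Equality then gives $a_w\le(\log m)/p_0$. For $q\in\mathcal Q$, define

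$$
\ell_q(z,y,w)=-a_w(z,y)-\log q(z\mid w),\qquad \bar\ell_q(y,w)=\sum_zq(z\mid w)\ell_q(z,y,w).
$$

Apply the supporting inequality to $q(\cdot\mid w)\otimes r$. It gives $H(r)+\sum_yr(y)\bar\ell_q(y,w)\le0$ for every law $r$. Maximizing over $r$ yields

$$
\sum_ye^{\bar\ell_q(y,w)}\le1. \tag{14}
$$

Let $T_q=\sum_i\{\ell_q(Z_i,Y_i,W_i)-\bar\ell_q(Y_i,W_i)\}$. Under a null with kernel $q$, the summands are independent and centered. Their variance is at most a constant $A_0(p_0)$, because $\sum_zq\log^2q\le m$. By Chebyshev's inequality, rejecting when $\min_qT_q>\sqrt{A_0n/\alpha}$ has level $\alpha$.

The function $\phi=-\log P_w(z,y)-a_w(z,y)$ is bounded in terms of $p_0$ and has mean $C(P)$ under $P$. By (14),

$$
\mathbb E_P\big(e^{\phi-\ell_q+\bar\ell_q}\mid W=w\big)=\sum_{z,y}q(z\mid w)e^{\bar\ell_q(y,w)}\le1.
$$

Markov's inequality and a union bound show that, with probability at least $1-\delta/2$,

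$$
\min_qT_q\ge\sum_i\phi(Z_i,Y_i,W_i)-\log|\mathcal Q|-\log(2/\delta).
$$

Chebyshev's inequality for the sum completes the proof.

**Part (b).** Choose optimal representations $P_w=\sum_u\mu_w(u)P_{w,u}$. Since $W$ has no atoms, we can partition $\mathbb R^p$ into cubes so small that $W_1,\dots,W_n$ lie in distinct cubes with probability at least $1-\delta/3$.

For each $j=1,\dots,N$, attach an independent uniform variable to every cube. Let $f_j(w)$ be the quantile of $\mu_w$ at the variable attached to the cube containing $w$. Define $P^j$ by keeping the law of $W$ and drawing $(Z,Y)$ from the product law $P_{w,f_j(w)}$. Let $\mathcal Q$ collect the resulting conditional laws of $Z$. Then every $P^j$ belongs to $H_0(\mathcal Q)$.

Let $L_j$ be the likelihood ratio of $n$ observations from $P^j$ relative to $P$. Given data in distinct cubes, the $L_j$ are i.i.d. with mean one. Truncate them at a level $D$, as in Lemma 2. The expected total variation distance between the uniform mixture and $P^{\otimes n}$ is then at most

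$$
\frac\delta3+\mathbb P\Big(\sum_{i\le n}\iota_i>\log D\Big)+\sqrt{D/N}.
$$

Here the $\iota_i$ are independent copies of $\log\{P_{W,U}(Z,Y)/P_W(Z,Y)\}$, where $U\sim\mu_W$ and $(Z,Y)\sim P_{W,U}$. They have mean $C(P)$ and variance bounded in terms of $p_0$.

Take $\log D=nC(P)+A_1\sqrt n$, with $A_1(p_0,\delta)$ large, and $N=\lceil9D/\delta^2\rceil$. The expected distance is at most $\delta$, so some realization of $f_1,\dots,f_N$ has distance at most $\delta$. For that model, every level-$\alpha$ test has power at most $\alpha+\delta$ against $P$. ∎
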